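\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathsf d}
\newcommand{\meas}{\mathfrak m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\haus}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
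\DeclareMathOperator{\adj}{adj}

\title[Maximal splitting under positive scalar curvature]{Maximal Splitting of Ricci Limit Spaces under Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a pointed Gromov--Hausdorff limit of $n$-manifolds with scalar curvature at least $2$ and a uniform, possibly negative, lower bound on Ricci curvature. We determine all spaces $Y$ for which $X$ can be isometric to $\R^{n-2}\times Y$. They are the point, the segments of length at most $\pi$, and the spheres and projective planes of Alexandrov curvature at least $1$. This proves the diameter conjecture of Wang, Xie, Zhu and Zhu in every dimension, without its hypotheses of non-collapsing and non-negative Ricci curvature. The main tool is a Bochner inequality for scalar curvature that survives collapse. We also find the optimal diameter bound under positive intermediate curvature and almost non-negative Ricci curvature, and we characterize the smooth closed limits.
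\end{abstract}

\maketitle

\section{Introduction}

Gromov's macroscopic dimension philosophy says that uniformly positive scalar curvature should confine two of the $n$ directions of a manifold. For a Ricci limit space this suggests that at most $n-2$ lines split off, and that the factor which then remains carries all of the curvature. This article makes the second expectation exact.

Wang, Xie, Zhu and Zhu \cite[Theorem 1.1]{WXZZ} studied non-collapsed limits $X$ of $n$-manifolds with $\Ric\ge0$ and $\Sc\ge2$. They showed that $X$ does not split off $\R^{n-1}$, and that if $X=\R^{n-2}\times Y$, then $Y$ is a non-negatively curved sphere or projective plane. For the sphere they obtained $\diam Y\le\pi\sqrt{2(n-1)/n}$, provided that $n\le8$ or $Y$ has no singular point. They conjectured that the optimal bound is $\pi$, attained only by spherical suspensions \cite[Conjecture 1.3]{WXZZ}. Our main theorem proves this and gives the complete list of factors under weaker hypotheses.

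\begin{theorem}\label{thm:main}
Let $n\ge3$ and $\Lambda\ge0$. Let $(X,\dist,p)$ be a pointed Gromov--Hausdorff (pGH) limit of complete $n$-manifolds $(M_i,g_i,p_i)$ with $\Ric_{g_i}\ge-\Lambda$ and $\Sc_{g_i}\ge2$. Suppose that $X$ is isometric to $\R^{n-2}\times Y$.
\begin{enumerate}
\item\label{it:nc} If the sequence is non-collapsed, then $Y$ is an Alexandrov space of curvature at least $1$, homeomorphic to $\mathbb S^2$ or $\R P^2$.
\item\label{it:c} If the sequence is collapsed, then $Y$ is a point or a segment of length at most $\pi$.
\item\label{it:diam} In both cases $\diam Y\le\pi$, so $X$ does not split off $\R^{n-1}$. Equality holds if and only if $Y$ is $[0,\pi]$ or the spherical suspension of a circle of length at most $2\pi$.
\end{enumerate}
Conversely, every space in \eqref{it:nc} and \eqref{it:c} occurs as such a factor, with $\Lambda=0$.
\end{theorem}

\begin{remark}
The constant $\Lambda$ is arbitrary and does not enter the conclusion, but some lower Ricci bound is needed. Without one, every proper geodesic space is a pGH limit of $n$-manifolds with $\Sc\ge2$: approximate it by a graph, and replace the vertices by small spheres and the edges by thin Gromov--Lawson necks \cite{GL}. Note also that only the metric of $X$ is assumed to split. When $\Lambda>0$ and the sequence collapses, the limit measure need not be a product.
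\end{remark}

Let us compare Theorem \ref{thm:main} with earlier work. B.~Zhu and X.~Zhu \cite{ZZ} proved the conjecture for $n=3$, and in all dimensions under non-negative sectional curvature. Antonelli \cite[Remark 4.2]{Ant} removed the non-collapsing hypothesis and proved $\diam Y\le C(n)$, with a non-sharp constant, when $\Ric_{g_i}\ge-\varepsilon_i$ and $\varepsilon_i\to0$. His article is one of three, with those of Ge \cite{Ge} and Kong--Zhu \cite{KZ}, that settled Gromov's volume growth conjecture. To find the sharp asymptotic constant in that conjecture, Li and Li \cite{LL} bound the area of a non-collapsed two-dimensional factor by $4\pi$, under $\Ric\ge0$, using the Bochner and Gauss--Bonnet formulas. Theirs is the closest result we know to the case $\Lambda=0$ of item \eqref{it:nc}.

\medskip
Next we allow any number of Euclidean factors. The intermediate curvature of Brendle--Hirsch--Johne \cite{BHJ} of an $r$-plane $W$ is
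\[
\cC_r(W)=\sum_{a=1}^r\sum_{b=a+1}^n\sec(e_a,e_b),
\]
where $e_1,\dots,e_n$ is an orthonormal basis whose first $r$ vectors span $W$. Thus $\cC_1=\Ric$ and $\cC_{n-1}=\Sc/2$. Antonelli's diameter bound holds for all these curvatures, and he records that its optimal constant is unknown \cite[Remark 4.2]{Ant}. The next theorem determines that constant.

\begin{theorem}\label{thm:inter}
Let $1\le k\le n-2$ and $K>0$. Let $\R^k\times Y$ be a pGH limit of complete $n$-manifolds with $\cC_{k+1}\ge K$ and $\Ric_{g_i}\ge-\varepsilon_i$, where $\varepsilon_i\to0$. Then $Y$ is a point or, with the measure induced by a limit measure, an $\RCD(K,n-k)$ space. In particular,
\[
\diam Y\le\pi\sqrt{\frac{n-k-1}{K}}.
\]
The bound is optimal, and equality forces $Y$ to be a rescaled spherical suspension.
\end{theorem}

For $k<n-2$ we do not know whether this diameter bound persists under a fixed negative lower Ricci bound.

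\medskip
Finally, we turn to the question, discussed in \cite{WXZZ}, of whether scalar curvature lower bounds are stable under Gromov--Hausdorff convergence with a lower Ricci bound. For smooth limits we give a complete answer.

\begin{theorem}\label{thm:smooth}
Let $n\ge3$, $\kappa\in\R$, and let $(\Sigma,g)$ be a closed connected Riemannian manifold of dimension $d$. Then $\Sigma$ is a Gromov--Hausdorff limit of closed $n$-manifolds with $\Sc\ge\kappa$ and a uniform lower Ricci bound if and only if one of the following holds:
\begin{enumerate}
\item $d=n$ and $\Sc_g\ge\kappa$;
\item $d=n-1$ and the first eigenvalue of $-2\Delta_g+\Sc_g$ is at least $\kappa$;
\item $d\le n-2$.
\end{enumerate}
\end{theorem}

The case $d=n-1$ is the one we need for Theorem \ref{thm:main}. For $d=n$, earlier stability theorems treat $C^0$ convergence \cite{Gro,Bam}, two-sided Ricci bounds \cite{Hon17}, lower sectional bounds \cite{LP}, and volume preserving intrinsic flat convergence in dimension three \cite{MY}. Under a lower Ricci bound the scalar curvature measures themselves need not converge \cite{HHL}.

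\medskip
We now describe the key idea. Bochner's formula for almost splitting maps was used to bound scalar curvature in \cite[Remark 3.1]{WXZZ} and \cite{CuM}. The wedge product of the differentials was brought in by Antonelli \cite[Proposition 3.1]{Ant}; see also \cite{KZ} and \cite[Lemma 2.2]{HHL}. These estimates have error terms quadratic in the Hessians. When $\Lambda>0$ the Hessians need not converge strongly, so a sharp result requires the error to have a sign. We show that it does for $1$-Lipschitz maps $u\colon M^n\to\R^{n-1}$, if Bochner's formula is applied to $\det\frac{I+G}2$, where $G$ is the Gram matrix of $u$. (The good behavior of this determinant for contracting maps is familiar from the study of graphs in higher codimension \cite{Wang}.) The weak form of the resulting inequality is linear in $\nabla G$ and involves no other second derivative than $\Delta u$. It therefore passes to every Ricci limit space.

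Section \ref{sec:prelim} collects the background, proves the Bochner inequality and passes it to the limit. The three theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ricci limit spaces and their calculus}

Throughout, $n\ge3$ and the $M_i$ are complete connected $n$-manifolds without boundary, with $\Ric_{g_i}\ge-\Lambda$, converging to $(X,\dist,p)$ inside a common metric space. Along a subsequence, the measures $\meas_i=\vol_{g_i}/\vol_{g_i}(B(p_i,1))$ converge to a measure $\meas$ of full support, and $(X,\dist,\meas)$ is an $\RCD(-\Lambda,n)$ space. The sequence is \emph{collapsed} if $\vol_{g_i}(B(p_i,1))\to0$. Let $\mathcal R_d$ be the set of points of $X$ at which every tangent cone is $\R^d$.

\begin{theorem}[\cite{CC}, {\cite[Theorems 1.18 and 1.20]{CN}}]\label{thm:structure}
There is an integer $d\le n$ such that $\mathcal R_d$ has full measure and $\meas\otimes\meas$-almost every pair of points is joined by a minimizing geodesic contained in $\mathcal R_d$. If the sequence is collapsed, no tangent cone of $X$ is $\R^n$. Otherwise $d=n$, the measure $\meas$ is a multiple of $\haus^n$, and no tangent cone is $\R^{n-1}\times[0,\infty)$.
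\end{theorem}

Let $Z$ be a proper $\RCD(-\Lambda,\infty)$ space with heat flow $P_t$, and let $\cD(Z)$ consist of the bounded functions in the domain of $\Delta$ whose Laplacian is bounded. For $0<t\le1$ one has $\Lip(P_tf)\le Ct^{-1/2}\|f\|_\infty$ and $|\nabla P_tv|\le e^{\Lambda t}P_t|\nabla v|$, with $C=C(\Lambda)$ \cite{AGS14,Sav}. Writing $v=P_tv-\int_0^tP_s\Delta v\,ds$, we obtain for $v\in\cD(Z)$
\begin{equation}\label{eq:grad}
\Lip(v)\le C(\|v\|_\infty+\|\Delta v\|_\infty),\qquad
|\nabla v|\le e^{\Lambda t}P_t|\nabla v|+C\sqrt t\,\|\Delta v\|_\infty\quad\text{a.e.}
\end{equation}
For an open set $U\subset X$, let $\cD_{\rm loc}(U)$ consist of the locally Lipschitz functions on $U$ with locally bounded Laplacian. Cut-off functions exist in $\cD(X)$ \cite{AMS16}, so such a function agrees with an element of $\cD(X)$ near any given compact subset of $U$.

We write $\dv(\psi\nabla v)=\ip{\nabla\psi}{\nabla v}+\psi\Delta v$, and $\Lip_c$ for the compactly supported Lipschitz functions. Call $h\in\cD(Z)$ a \emph{test function} if $\Delta h\in H^{1,2}$. Then $|\nabla h|^2\in H^{1,2}$, and
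\begin{equation}\label{eq:gamma}
\gamma_h(\varphi)=\int\Big(-\tfrac12\ip{\nabla\varphi}{\nabla|\nabla h|^2}+\Delta h\,\dv(\varphi\nabla h)\Big)d\meas_Z,\qquad\varphi\in\Lip_c(Z),
\end{equation}
defines a Radon measure with $\gamma_h\ge-\Lambda|\nabla h|^2\meas_Z$ \cite{Sav}. In particular its singular part is non-negative. We use the Bakry--\'Emery criterion in the following form; as usual, it suffices to check it on test functions.

\begin{theorem}[\cite{EKS,AMS19,CaM}]\label{thm:BE}
Let $K>0$ and $N>1$. If $\gamma_h\ge\big(\frac1N(\Delta h)^2+K|\nabla h|^2\big)\meas_Z$ for every test function $h$, then $Z$ is an $\RCD(K,N)$ space. In particular $\diam Z\le\pi\sqrt{(N-1)/K}$.
\end{theorem}

We also use the following facts on convergence of functions along $M_i\to X$, from \cite{GMS}, \cite[Sections 3 and 5]{AH17} and \cite[Lemma 2.10]{AH18}.
\begin{enumerate}
\item[(F1)] Strong $L^2$ convergence is preserved by heat flows, by resolvents, and by products of uniformly bounded sequences. The integral of the product of a strongly and a weakly convergent sequence converges.
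\item[(F2)] Let $v_i\to v$ strongly in $H^{1,2}$, with uniformly bounded gradients. Then $|\nabla v_i|\to|\nabla v|$ strongly in $L^2$. If $w_i\to w$ in $L^2$ with bounded $H^{1,2}$ norms, then $w\in H^{1,2}$ and $\ip{\nabla v_i}{\nabla w_i}\to\ip{\nabla v}{\nabla w}$ weakly in $L^2$. This convergence is strong if $w_i$ satisfies the same hypotheses as $v_i$.
\item[(F3)] If $x_i\to x$, every non-negative $\varphi\in\Lip_c(B(x,R))$ is the strong $H^{1,2}$ limit of non-negative, uniformly Lipschitz functions $\varphi_i\in\Lip_c(B(x_i,R))$.
\end{enumerate}

The \emph{Gram matrix} of $u=(u_1,\dots,u_l)$ is $G_{ab}=\ip{\nabla u_a}{\nabla u_b}$.

\begin{lemma}\label{lem:approx}
For $u\in\cD(X)^l$ there are smooth maps $u^i\in\cD(M_i)^l$, with Gram matrices $G^i$, such that:
\begin{enumerate}
\item $u^i$, $\nabla u^i$ and $\Delta u^i$ are bounded in $L^\infty$, and $\Hess u^i$ is bounded in $L^2(\meas_i)$, uniformly in $i$;
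\item $u^i\to u$ strongly in $H^{1,2}$, and $\Delta u^i\to\Delta u$ strongly in $L^2$;
\item $G^i\to G$ strongly in $L^2$ with bounded $H^{1,2}$ norms, so that $G\in H^{1,2}$;
\item if $G\le I$ almost everywhere on an open set $U$ and $x_i\to x\in U$, then the largest eigenvalue of $G^i(x_i)$ has upper limit at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose uniformly bounded $f^i\in C_c^\infty(M_i,\R^l)$ converging strongly in $L^2$ to $u-\Delta u$, and put $u^i=(1-\Delta)^{-1}f^i$. Then $u^i$ and $\Delta u^i=u^i-f^i$ are uniformly bounded and converge strongly by (F1). The energies $-\int u^i\cdot\Delta u^i$ converge as well, which gives (2). The gradient bound in (1) follows from \eqref{eq:grad}. The Hessian bound follows from the integrated Bochner inequality $\int|\Hess v|^2\le\int((\Delta v)^2+\Lambda|\nabla v|^2)$. Item (3) follows from (1), (2) and (F2).

For (4), fix a unit vector $\xi\in\R^l$ and let $v_i=\xi\cdot u^i$ and $v=\xi\cdot u$. For fixed $t$, the functions $P_t|\nabla v_i|$ are uniformly Lipschitz and converge in $L^2$ to $P_t|\nabla v|$, so they converge pointwise. By \eqref{eq:grad},
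\[
\limsup_{i\to\infty}|\nabla v_i|(x_i)\le e^{\Lambda t}P_t|\nabla v|(x)+C'\sqrt t .
\]
Since $|\nabla v|$ is bounded, and is at most $1$ near $x$, the right side has upper limit at most $1$ as $t\to0$. The matrices $G^i(x_i)$ are bounded, so this proves (4).
\end{proof}

The next lemma is part of the splitting theorem when $\Lambda=0$ \cite{Gig}.

\begin{lemma}\label{lem:factor}
Suppose that $X=\R^k\times Y$ isometrically and that $\meas$ is invariant under the translations of $\R^k$. Then $\meas=\mathcal L^k\otimes\meas_Y$, and $(Y,\dist_Y,\meas_Y)$ is an $\RCD(-\Lambda,\infty)$ space.
\end{lemma}

\begin{proof}
The product form follows from the uniqueness of Haar measure. Let $\nu$ be Lebesgue measure on the unit cube, and let $\mu_0,\mu_1$ be probability measures on $Y$ with finite entropy and second moment. Then $W_2(\nu\otimes\mu_0,\nu\otimes\mu_1)=W_2(\mu_0,\mu_1)$. Hence a geodesic joining the two products has constant first marginal $\nu$ and projects to a geodesic over $Y$. By Jensen's inequality the projection does not increase the entropy, and it preserves the entropy at the endpoints. So $Y$ is $\CD(-\Lambda,\infty)$.

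A Lipschitz function on $Y$ has the same slope as its lift to $X$, and on $X$ the slope equals the minimal weak upper gradient almost everywhere \cite{Che}. Thus the integral of the squared slope is a quadratic form on $\Lip_c(Y)$. So is its relaxation, the Cheeger energy.
\end{proof}

In this situation the calculus tensorizes \cite{AGS15}. Functions on $\R^k$ and functions on $Y$ have orthogonal gradients, and their Laplacians can be computed in the factors.

We say that an open set $U\subset X$ is \emph{smooth} if it carries a smooth Riemannian metric $g$, without boundary, whose distance agrees locally with $\dist$. The following is a local version of a result of Han \cite{Han}.

\begin{lemma}\label{lem:density}
On a smooth open set $U$ we have $\meas=e^\psi\vol_g$, where $\psi$ is locally semiconcave. In particular $\psi$ is locally Lipschitz, and $\Hess\psi$ is a Radon measure with non-positive singular part.
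\end{lemma}

\begin{proof}
Work in a small convex ball $W\subset U$ of dimension $d$. Let $\omega_d$ be the volume of the unit ball of $\R^d$, and put
\[
\theta(x)=\liminf_{r\to0}\frac{\meas(B(x,r))}{\omega_dr^d}\in[0,\infty].
\]
Let $\sigma\colon[0,1]\to W$ be a geodesic of length $\ell$, and let $0<t<1$. Jacobi fields along $\sigma$ satisfy $|J''|\le C\ell^2|J|$. Hence the $t$-intermediate points between $B(\sigma_0,r)$ and $B(\sigma_1,r)$ lie in the ball about $\sigma_t$ of radius $(1+Ct(1-t)\ell^2)r+o(r)$. The Brunn--Minkowski inequality for $\CD(-\Lambda,n)$ spaces \cite[Theorem 30.7]{Vil} now gives, with a larger $C$,
\begin{equation}\label{eq:BM}
\theta(\sigma_t)^{1/n}\ge(1-t)e^{-Ct\ell^2}\theta(\sigma_0)^{1/n}+te^{-C(1-t)\ell^2}\theta(\sigma_1)^{1/n}.
\end{equation}
If $\theta$ were infinite at one point, it would be infinite on all of $W$, contradicting the differentiation theorem for Radon measures. So $\theta$ is finite everywhere, and therefore $\meas=\theta\,\vol_g$ on $W$. As $\meas(W)>0$, the function $\theta$ is positive somewhere, hence everywhere by \eqref{eq:BM}. Taking logarithms in \eqref{eq:BM} and using their concavity shows that $\psi=\log\theta$ is semiconcave along geodesics. The last assertion is the standard regularity of such functions \cite{Ban}.
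\end{proof}

\subsection{A Bochner inequality for scalar curvature}

In this subsection $u=(u_1,\dots,u_{n-1})$. The indices $a,b$ run from $1$ to $n-1$, and an index occurring once up and once down is summed. We use the following polynomials in the Gram matrix, where $\adj$ denotes the adjugate:
\[
D=\det G,\qquad\widehat G=\adj G,\qquad\Pi=\det\frac{I+G}2,\qquad A=\adj\frac{I+G}2,\qquad E=\tr(AG)-(n-1)D.
\]
At $G=I$ we have $D=1$ and $E=0$. For a smooth map $u$ on a Riemannian $n$-manifold, define
\begin{equation}\label{eq:S}
S(u)=\Delta\Big(\Pi+\frac D2\Big)-\dv\Big(\dv\big(\widehat G^{ab}\nabla u_a\big)\nabla u_b\Big)-A^{ab}\ip{\nabla\Delta u_a}{\nabla u_b}.
\end{equation}

\begin{proposition}\label{prop:bochner}
Let $u$ be a smooth map from a Riemannian $n$-manifold to $\R^{n-1}$.
\begin{enumerate}
\item At every point where $G\le I$ and $\Ric\ge-\Lambda$,
\begin{equation}\label{eq:bochner}
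S(u)\ge D\,\Sc-\Lambda E .
\end{equation}
\item Suppose that at a point $x$ there are an orthonormal coframe $e^1,\dots,e^n$ and a number $y$ such that $du_a=e^a$ for all $a$, $\Hess u_1=y(e^1\otimes e^1+e^n\otimes e^n)$, and $\Hess u_a=0$ for $a\ge2$. Then $S(u)(x)=\Sc(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a local orientation and let $V$ be the vector field dual to $*(du_1\wedge\dots\wedge du_{n-1})$. Then $\dv V=0$ and
\[
V\otimes V=D\,g^{-1}-\widehat G^{ab}\nabla u_a\otimes\nabla u_b .
\]
Take the divergence, and note that $\widehat G^{ab}\nabla_{\nabla u_a}\nabla u_b=\frac12\widehat G^{ab}\nabla G_{ab}=\frac12\nabla D$. This gives
\[
\nabla_VV=\tfrac12\nabla D-\dv\big(\widehat G^{ab}\nabla u_a\big)\nabla u_b .
\]
Since $\dv V=0$, we also have $\dv(\nabla_VV)=\Ric(V,V)+\tr(\nabla V\circ\nabla V)$.

Next put $P=(I+G)/2$, so that $A=\Pi P^{-1}$. For an orthonormal basis $e_1,\dots,e_n$,
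\[
\Delta\Pi=\tr(A\,\Delta P)+\Pi\sum_{j=1}^n\Big(\big(\tr P^{-1}\nabla_jP\big)^2-\tr\big((P^{-1}\nabla_jP)^2\big)\Big).
\]
Bochner's formula for $\Delta P_{ab}=\frac12\Delta G_{ab}$ now yields the identity
\begin{equation}\label{eq:identity}
S(u)=A^{ab}\Ric(\nabla u_a,\nabla u_b)+\Ric(V,V)+Q+\tr(\nabla V\circ\nabla V),
\end{equation}
where
\[
Q=A^{ab}\ip{\Hess u_a}{\Hess u_b}+\Pi\sum_j\Big(\big(\tr P^{-1}\nabla_jP\big)^2-\tr\big((P^{-1}\nabla_jP)^2\big)\Big).
\]

We claim that $Q\ge|\nabla V|^2$ whenever $G\le I$. The right side of \eqref{eq:identity} depends continuously on the $2$-jet of $u$, so for this claim and for \eqref{eq:bochner} we may assume $D>0$. After an orthogonal change of coordinates in $\R^{n-1}$, at the given point $\nabla u_a=s_ae_a$ with $0<s_a\le1$, and $V=\sqrt D\,e_n$. Put
\[
h^a_{ij}=\frac{\Hess u_a(e_i,e_j)}{s_a},\qquad t_a=\frac{2s_a^2}{1+s_a^2}\in(0,1],\qquad T=t_1\cdots t_{n-1}=\frac D\Pi .
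\]
Then $\nabla_jP_{ab}=\frac12s_as_b(h^a_{bj}+h^b_{aj})$. Differentiating $|V|^2=D$ and $\ip V{\nabla u_a}=0$ gives
\begin{equation}\label{eq:nablaV}
\nabla_jV=\sqrt D\Big(\Big(\sum_ah^a_{aj}\Big)e_n-\sum_ah^a_{nj}e_a\Big).
\end{equation}
Substituting in $Q$, we find
\begin{align}
\frac Q\Pi&=\sum_j\bigg[\sum_at_a\sum_{i=1}^n(h^a_{ij})^2+\Big(\sum_at_ah^a_{aj}\Big)^2-\frac14\sum_{a,b}t_at_b\big(h^a_{bj}+h^b_{aj}\big)^2\bigg]\notag\\
&=\sum_j\bigg[\sum_at_a(h^a_{nj})^2+\sum_{a,b}t_a(1-t_b)(h^a_{bj})^2+\Big(\sum_at_ah^a_{aj}\Big)^2+\frac14\sum_{a,b}t_at_b\big(h^a_{bj}-h^b_{aj}\big)^2\bigg].\label{eq:Q}
\end{align}
All terms in \eqref{eq:Q} are non-negative. Let $\xi_a$ be independent random variables, equal to $1$ with probability $t_a$ and to $0$ otherwise. They all equal $1$ with probability $T$, so for any real numbers $z_a$,
\[
\sum_at_a(1-t_a)z_a^2+\Big(\sum_at_az_a\Big)^2=\mathbb E\Big(\sum_a\xi_az_a\Big)^2\ge T\Big(\sum_az_a\Big)^2 .
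\]
Apply this with $z_a=h^a_{aj}$, and use $t_a\ge T$ in the first sum of \eqref{eq:Q}. We obtain
\[
Q\ge D\sum_j\bigg[\sum_a(h^a_{nj})^2+\Big(\sum_ah^a_{aj}\Big)^2\bigg]=|\nabla V|^2,
\]
as claimed. Hence $Q+\tr(\nabla V\circ\nabla V)\ge0$.

The curvature terms in \eqref{eq:identity} equal
\[
\sum_a\Pi t_a\Ric(e_a,e_a)+D\Ric(e_n,e_n)=D\,\Sc+\sum_a(\Pi t_a-D)\Ric(e_a,e_a).
\]
The numbers $\Pi t_a-D$ are non-negative and their sum is $E$. This proves (1).

In the situation of (2), all $t_a$ equal $1$, and \eqref{eq:Q} gives $Q=2y^2$. By \eqref{eq:nablaV}, the only derivatives of $V$ that can be non-zero are $\nabla_1V=ye_n$ and $\nabla_nV=-ye_1$. So $\tr(\nabla V\circ\nabla V)=-2y^2$, and \eqref{eq:identity} reduces to $S(u)=\Sc$.
\end{proof}

\subsection{Scalar curvature bounds in the limit}

For $u\in\cD_{\rm loc}(U)^{n-1}$ and $\varphi\in\Lip_c(U)$, the weak form of \eqref{eq:S} is
\begin{equation}\label{eq:weak}
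\cS_u(\varphi)=\int\Big(-\ip{\nabla\varphi}{\nabla(\Pi+\tfrac12D)}+\dv\big(\widehat G^{ab}\nabla u_a\big)\ip{\nabla u_b}{\nabla\varphi}+\Delta u_a\,\dv\big(\varphi A^{ab}\nabla u_b\big)\Big)d\meas .
\end{equation}
This makes sense on $X$ by Lemma \ref{lem:approx}(3).

\begin{theorem}\label{thm:stable}
Suppose that $\Sc_{g_i}\ge\kappa$. Let $U\subset X$ be open, and let $u\in\cD_{\rm loc}(U)^{n-1}$ satisfy $G\le I$ almost everywhere. Then for every non-negative $\varphi\in\Lip_c(U)$,
\begin{equation}\label{eq:stable}
\cS_u(\varphi)\ge\int\varphi\,(\kappa D-\Lambda E)\,d\meas .
\end{equation}
\end{theorem}

\begin{proof}
By a partition of unity we may assume that $\varphi\in\Lip_c(B(x,R))$ with $\overline B(x,R)\subset U$. After cutting off $u$ and shrinking $U$, we may also assume $u\in\cD(X)^{n-1}$. Take $u^i$ from Lemma \ref{lem:approx} and $\varphi_i$ from (F3), and fix $0<\lambda<1$. By Lemma \ref{lem:approx}(4) and compactness, the Gram matrix of $\lambda u^i$ is at most $I$ on $B(x_i,R)$ for all large $i$. Multiplying \eqref{eq:bochner} by $\varphi_i$ and integrating by parts gives \eqref{eq:stable} on $M_i$ for the pair $(\lambda u^i,\varphi_i)$.

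Expand both integrands by the chain rule. Each term is a polynomial in
\[
G^i_{ab},\qquad\Delta u^i_a,\qquad\varphi_i,\qquad\ip{\nabla u^i_a}{\nabla\varphi_i},
\]
multiplied by at most one factor of the form $\ip{\nabla G^i_{ab}}{\nabla u^i_c}$ or $\ip{\nabla G^i_{ab}}{\nabla\varphi_i}$. The displayed functions are uniformly bounded and converge strongly in $L^2$. The remaining factors converge weakly by (F2), and all terms are supported in $B(x_i,R)$. By (F1) we obtain \eqref{eq:stable} on $X$ for $(\lambda u,\varphi)$. Both sides are polynomials in $\lambda$, and we let $\lambda\to1$.
\end{proof}

On a smooth open set, \eqref{eq:stable} recovers the scalar curvature.

\begin{proposition}\label{prop:smooth}
Suppose that $\Sc_{g_i}\ge\kappa$, and let $(U,g)$ be a smooth open subset of $X$ of dimension $d$.
\begin{enumerate}
\item If $d=n$, then $\Sc_g\ge\kappa$.
\item If $d=n-1$, then the density $f$ of $\meas$ satisfies $-2\Delta_gf+\Sc_gf\ge\kappa f$ in the sense of distributions. Moreover,
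\begin{equation}\label{eq:spectral}
\int_U\big(2|\nabla\varphi|^2+\Sc_g\,\varphi^2\big)\,d\vol_g\ge\kappa\int_U\varphi^2\,d\vol_g\qquad\text{for all }\varphi\in C_c^\infty(U).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Theorem \ref{thm:structure}, $\meas$ is a multiple of $\vol_g$ on $U$. Let $u$ consist of $n-1$ normal coordinates at a point $x$. For $0<\lambda<1$, the Gram matrix of $\lambda u$ is at most $I$ near $x$. So Theorem \ref{thm:stable} gives
\[
S(\lambda u)(x)\ge\kappa\lambda^{2(n-1)}-\Lambda E(\lambda^2I).
\]
Let $\lambda\to1$ and apply Proposition \ref{prop:bochner}(2) with $y=0$.

(2) Write $f=e^\psi$ as in Lemma \ref{lem:density}. The Laplacian of $X$ acts on smooth functions on $U$ as $\Delta_g+\ip{\nabla\psi}{\nabla\cdot}$, so they belong to $\cD_{\rm loc}(U)$. For smooth $u$, integration by parts gives $\cS_u(\varphi)=\int\varphi e^\psi\,dS_\psi(u)$, where $S_\psi(u)$ is the measure obtained by reading \eqref{eq:S} with the weighted divergence and Laplacian. It has the form
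\begin{equation}\label{eq:Spsi}
S_\psi(u)=-\big(A^{ab}+\widehat G^{ab}\big)\Hess\psi(\nabla u_a,\nabla u_b)+q_u(\nabla\psi)\,\vol_g,
\end{equation}
where $q_u$ is a polynomial whose smooth coefficients depend only on $u$ and $g$.

Almost every $x\in U$ is a Lebesgue point of $\nabla\psi$ at which, in a chart,
\[
\big|\Hess\psi-H\vol_g\big|(B(x,r))=o(r^{n-1})
\]
for some symmetric form $H$. Fix such a point and a smooth function $\tilde\psi$ with $\nabla\tilde\psi(x)=\nabla\psi(x)$ and $\Hess\tilde\psi(x)=H$. By \eqref{eq:Spsi}, for every smooth $u$ the measures $S_\psi(u)$ and $S_{\tilde\psi}(u)$ have the same density at $x$. The density of the latter is the function $S(u)$ computed on the $n$-dimensional warped product $\tilde g=g+e^{2\tilde\psi}d\vartheta^2$, with $u$ independent of $\vartheta$.

Choose normal coordinates at $x$ with $\nabla\tilde\psi(x)=y\,\partial_1$, and take
\[
u=\big(x_1+\tfrac y2x_1^2,\ x_2,\ \dots,\ x_{n-1}\big).
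\]
Let $e_n$ be the unit vertical vector of the warped product. Then $\Hess_{\tilde g}u_a(e_n,e_n)=\ip{\nabla\tilde\psi}{\nabla u_a}$, the mixed components vanish, and the horizontal components are those of $\Hess_gu_a$. So Proposition \ref{prop:bochner}(2) applies over $x$. As in (1), apply Theorem \ref{thm:stable} to $\lambda u$, take densities at $x$, and let $\lambda\to1$. This gives
\[
\kappa\le\Sc_{\tilde g}(x)=\Sc_g(x)-2\tr H-2|\nabla\psi(x)|^2 .
\]
The singular part of $-\Delta_g\psi$ is non-negative. Hence, as measures,
\[
-2\Delta_g\psi+\big(\Sc_g-\kappa-2|\nabla\psi|^2\big)\vol_g\ge0 .
\]
Multiplying by $f$ gives the first assertion. Testing against $\varphi^2$ and using $4\varphi\ip{\nabla\varphi}{\nabla\psi}-2\varphi^2|\nabla\psi|^2\le2|\nabla\varphi|^2$ gives \eqref{eq:spectral}.
\end{proof}

\section{Proofs of Main Theorems}\label{sec:proofs}

We begin with Theorem \ref{thm:main}. The tangent cones of $X$ at $(x,y)$ are the products of $\R^{n-2}$ with the tangent cones of $Y$ at $y$.

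\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Item \eqref{it:nc}.} The measure $\meas$ is a multiple of $\haus^n$, so Lemma \ref{lem:factor} applies. Let $h$ be a test function on $Y$. Let $W\subset Y$ be open, and let $c>0$ be such that $|\nabla h|^2\le c$ almost everywhere on $W$. On $\R^{n-2}\times W$ consider
\[
u=(x_1,\dots,x_{n-2},v),\qquad v=h/\sqrt c .
\]
With $\rho=|\nabla v|^2\le1$, we have $G=\mathrm{diag}(1,\dots,1,\rho)$ and
\[
D=\rho,\qquad\Pi=\frac{1+\rho}2,\qquad E=\frac{n-2}2(1-\rho),
\]
while $\widehat G=\mathrm{diag}(\rho,\dots,\rho,1)$ and $A=\mathrm{diag}(\Pi,\dots,\Pi,1)$. Take $\varphi=\varphi_1(x)\varphi_2(y)$ with non-negative $\varphi_1\in C_c^\infty(\R^{n-2})$ and $\varphi_2\in\Lip_c(W)$, where $\int\varphi_1=1$. In \eqref{eq:weak} the terms with $a\le n-2$ vanish, because $\Delta x_a=0$ and $\dv(\rho\nabla x_a)=0$. What remains is
\begin{align*}
\cS_u(\varphi)&=\int_Y\Big(-\ip{\nabla\varphi_2}{\nabla\rho}+\Delta v\,\ip{\nabla v}{\nabla\varphi_2}+\Delta v\,\dv(\varphi_2\nabla v)\Big)d\meas_Y\\
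&=2\gamma_v(\varphi_2)-\int_Y\varphi_2(\Delta v)^2\,d\meas_Y .
\end{align*}
Theorem \ref{thm:stable} with $\kappa=2$ therefore gives
\begin{equation}\label{eq:local}
\gamma_h\ge\Big(\tfrac12(\Delta h)^2+|\nabla h|^2-\tfrac{(n-2)\Lambda}4\big(c-|\nabla h|^2\big)\Big)\meas_Y\qquad\text{on }W.
\end{equation}

To remove the last term, put $F_t=e^{\Lambda t}P_t|\nabla h|+C\sqrt t\,\|\Delta h\|_\infty$. This function is continuous, and it dominates $|\nabla h|$ by \eqref{eq:grad}. Apply \eqref{eq:local} to $W=\{F_t^2<c\}$ for each rational $c>0$. It follows that the absolutely continuous part of $\gamma_h$ has density at least
\[
\tfrac12(\Delta h)^2+|\nabla h|^2-\tfrac{(n-2)\Lambda}4\big(F_t^2-|\nabla h|^2\big)
\]
almost everywhere on $Y$. Along a sequence $t\to0$ we have $F_t\to|\nabla h|$ almost everywhere. Since the singular part of $\gamma_h$ is non-negative,
\[
\gamma_h\ge\big(\tfrac12(\Delta h)^2+|\nabla h|^2\big)\meas_Y .
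\]
By Theorem \ref{thm:BE}, $Y$ is a compact $\RCD(1,2)$ space.

By Theorem \ref{thm:structure}, the tangent cone of $Y$ is $\R^2$ almost everywhere. A compact $\RCD(K,N)$ space of essential dimension $N$ has a multiple of $\haus^N$ as its measure \cite{Hon20}. An $\RCD(1,2)$ space with measure $\haus^2$ is an Alexandrov space of curvature at least $1$ \cite{LS}. If $Y$ had boundary, some tangent cone of $X$ would be a half-space, which Theorem \ref{thm:structure} excludes. So $Y$ is a closed surface. Its universal cover also has curvature at least $1$ and is therefore compact. Hence $Y$ is homeomorphic to $\mathbb S^2$ or $\R P^2$.

\smallskip
\emph{Item \eqref{it:c}.} Suppose that $Y$ is not a point. Then each tangent cone of $Y$ contains a ray, so the integer $d$ in Theorem \ref{thm:structure} is $n-1$. Project the geodesics given by that theorem to $Y$. We see that a dense set of pairs of distinct points of $Y$ are joined by segments $\sigma$ along which every tangent cone of $Y$ is $\R$. Call these segments \emph{regular}.

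The interior of a regular segment $\sigma$ is open in $Y$. Otherwise there is a point $z\notin\sigma$ with a nearest point $z'$ in the interior of $\sigma$. On a segment from $z'$ to $z$, the point at distance $s$ from $z'$ has distance $s$ from $\sigma$. So a tangent cone at $z'$ contains a line and a point off that line, and it is not $\R$.

If $\sigma$ has length $L$, it follows that $\R^{n-2}\times(0,L)$ is a flat open subset of $X$ of dimension $n-1$. By \eqref{eq:spectral} with $\kappa=2$, we have $\int|\nabla\varphi|^2\ge\int\varphi^2$ for all compactly supported $\varphi$ on this slab. The bottom of its Dirichlet spectrum is $\pi^2/L^2$, so $L\le\pi$. By density, $\diam Y\le\pi$.

Let $O$ be the set of points of $Y$ that have a neighborhood isometric to an open interval. It contains the interiors of all regular segments, so it is dense. Given two points of $O$, there is a regular segment whose endpoints lie in their interval neighborhoods, as close to them as we wish, and this segment is contained in $O$. Thus $O$ is a connected one-dimensional Riemannian manifold whose length metric equals $\dist_Y$. Its completion $Y$ is bounded, so it is a segment or a circle. A circle is impossible: \eqref{eq:spectral} would then hold on all of the flat manifold $\R^{n-2}\times\mathbb S^1$, whose spectrum starts at $0$.

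\smallskip
\emph{Item \eqref{it:diam}.} An Alexandrov space of curvature at least $1$ has diameter at most $\pi$, and equality holds only for a spherical suspension \cite[Section 10.4]{BBI}. If the suspension is a closed surface, its base is a circle of length at most $2\pi$. Conversely, all these suspensions have diameter $\pi$. Together with \eqref{it:nc} and \eqref{it:c}, this proves \eqref{it:diam}.

\smallskip
\emph{The converse.} Every closed Alexandrov surface of curvature at least $1$ is a Gromov--Hausdorff limit of smooth closed surfaces $Y_i$ of curvature at least $1$ \cite{IRV,Ric}. The segment $[0,L]$ with $L\le\pi$ is a limit of suspensions over shrinking circles, scaled by $L/\pi$, and a point is a limit of shrinking round spheres. So these spaces are also limits of such $Y_i$. In each case take $M_i=\R^{n-2}\times Y_i$.
\end{proof}

In Theorem \ref{thm:inter} the Hessians of the splitting functions tend to zero, so no sign condition on the error terms is needed.

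\begin{proof}[Proof of Theorem \ref{thm:inter}]
Assume that $Y$ is not a point and put $N=n-k$. The limit is an $\RCD(0,n)$ space. By the splitting theorem \cite{Gig}, $\meas=\mathcal L^k\otimes\meas_Y$ and $Y$ is an $\RCD(0,N)$ space. Fix a test function $h$ on $Y$, and take $\varphi=\varphi_1(x)\varphi_2(y)\ge0$ as in the previous proof, with $\varphi\in\Lip_c(B(p,R))$. Let $\varphi_i$ be given by (F3). Apply Lemma \ref{lem:approx} to a map that equals $(x_1,\dots,x_k,h)$ on $B(p,3R)$, and call the approximations $(u^i_1,\dots,u^i_k,h_i)$. Write $v_1,\dots,v_{k+1}$ for their gradients and $G^i$ for their Gram matrix.

First we show that
\begin{equation}\label{eq:hess0}
\int_{B(p_i,R)}|\Hess u^i_a|^2\,d\meas_i\to0\qquad(a\le k).
\end{equation}
Take a non-negative $\eta\in\Lip_c(B(p,3R))$ equal to $1$ on $B(p,2R)$, with approximations $\eta_i$ from (F3). These converge uniformly, so $\eta_i\ge\frac12$ on $B(p_i,R)$ for large $i$. By Bochner's formula and (F1), (F2),
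\[
\int\eta_i\big(|\Hess u^i_a|^2+\Ric(v_a,v_a)\big)d\meas_i=\gamma_{u^i_a}(\eta_i)\to\gamma_{x_a}(\eta)=0 .
\]
Since $\Ric\ge-\varepsilon_i$, this proves \eqref{eq:hess0}.

For a $(k+1)$-plane $W$, the number $\cC_{k+1}(W)$ is the trace of $\Ric$ on $W$ minus the trace of the curvature operator on $\wedge^2W$. Express these traces in the basis $v_1,\dots,v_{k+1}$ and multiply by $\det G^i$. The hypothesis becomes
\begin{equation}\label{eq:poly}
\sum_{a,b}(\adj G^i)^{ab}\Ric(v_a,v_b)-\sum_{a<b,\ c<d}q_{abcd}(G^i)\,\mathrm{Rm}(v_a,v_b,v_d,v_c)\ge K\det G^i .
\end{equation}
Here all indices run from $1$ to $k+1$. By Jacobi's formula for the minors of an inverse matrix, each $q_{abcd}$ is a signed minor of $G^i$, hence a polynomial. By continuity, \eqref{eq:poly} also holds when the vectors are linearly dependent.

Let $\Theta_i$ be the Gram matrix of $v_1,\dots,v_k$, and let $\theta_i=\det\Theta_i$. One term on the left of \eqref{eq:poly} is $\theta_i\Ric(\nabla h_i,\nabla h_i)$. Every other term has some $v_a$ with $a\le k$ in a slot of the curvature tensor. By the Ricci identity, such a term equals $\ip{\nabla\Hess u^i_a}{T_i}$, where $T_i$ is a tensor polynomial in the metric and $v_1,\dots,v_{k+1}$. By Lemma \ref{lem:approx}(1), $\varphi_iT_i$ is bounded in $H^{1,2}$. Integration by parts and \eqref{eq:hess0} then give $\int\varphi_i\ip{\nabla\Hess u^i_a}{T_i}\,d\meas_i\to0$. Hence
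\begin{equation}\label{eq:ric}
\liminf_{i\to\infty}\int\varphi_i\theta_i\Ric(\nabla h_i,\nabla h_i)\,d\meas_i\ge K\int\varphi|\nabla h|^2\,d\meas .
\end{equation}

Now put $b_i=\sum_{a,b\le k}(\adj\Theta_i)^{ab}\Hess h_i(v_a,v_b)$. Where $\theta_i>0$, the trace of $\Hess h_i$ on the $N$-plane orthogonal to $v_1,\dots,v_k$ is $\Delta h_i-b_i/\theta_i$. The Cauchy--Schwarz inequality gives
\[
\theta_i|\Hess h_i|^2\ge\frac1N\big(\theta_i(\Delta h_i)^2-2b_i\Delta h_i\big),
\]
and by continuity in the vectors this also holds where $\theta_i=0$. For $a,b\le k$,
\[
\Hess h_i(v_a,v_b)=\ip{v_a}{\nabla G^i_{b,k+1}}-\Hess u^i_b(v_a,v_{k+1}).
\]
The limit of $G^i_{b,k+1}$ vanishes on $B(p,3R)$. So (F2) and \eqref{eq:hess0} show that $b_i\to0$ weakly in $L^2$ on $B(p_i,R)$. On these balls we also have $\theta_i\to1$ and $\nabla\theta_i\to0$ strongly in $L^2$. Therefore
\begin{equation}\label{eq:dim}
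\liminf_{i\to\infty}\int\varphi_i\theta_i|\Hess h_i|^2\,d\meas_i\ge\frac1N\int\varphi(\Delta h)^2\,d\meas .
\end{equation}

By Bochner's formula, the sum of the integrals on the left of \eqref{eq:ric} and \eqref{eq:dim} is $\gamma_{h_i}(\varphi_i\theta_i)$. By (F1), (F2) and the convergence of $\theta_i$, it tends to $\gamma_h(\varphi_2)$. Thus $\gamma_h\ge(\frac1N(\Delta h)^2+K|\nabla h|^2)\meas_Y$. Theorem \ref{thm:BE} gives the $\RCD(K,N)$ condition and the diameter bound. The equality case is Ketterer's maximal diameter theorem \cite{Ket}.

To see that the bound is optimal, consider $\R^k\times\mathbb S^N$ with the unit sphere. Here $\cC_{k+1}(W)$ is $\Sc/2$ minus the sum of the sectional curvatures over the pairs in an orthonormal basis of $W^\perp$. Since $\dim W^\perp=N-1$, we get $\cC_{k+1}\ge\binom N2-\binom{N-1}2=N-1$, while $\diam\mathbb S^N=\pi$.
\end{proof}

It remains to characterize the smooth closed limits.

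\begin{proof}[Proof of Theorem \ref{thm:smooth}]
A limit has dimension at most $n$, and the conditions for $d=n$ and $d=n-1$ are necessary by Proposition \ref{prop:smooth}.

Conversely, for $d=n$ take the constant sequence. For $d=n-1$, let $f>0$ be a first eigenfunction of $-2\Delta_g+\Sc_g$, with eigenvalue $\lambda_1\ge\kappa$. The metrics $g+\varepsilon^2f^2d\vartheta^2$ on $\Sigma\times\mathbb S^1$ have scalar curvature $\Sc_g-2\Delta_gf/f=\lambda_1$. They are locally isometric to one another, so they share a lower Ricci bound, and they converge to $\Sigma$ as $\varepsilon\to0$. For $d\le n-2$, take the product of $\Sigma$ with a round $(n-d)$-sphere of radius $\varepsilon\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS14} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem{AGS15} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).

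\bibitem{AH17} L. Ambrosio and S. Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in Measure Theory in Non-Smooth Spaces, De Gruyter, 2017; arXiv:1605.07908.

\bibitem{AH18} L. Ambrosio and S. Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem{AMS16} L. Ambrosio, A. Mondino and G. Savar\'e, \emph{On the Bakry--\'Emery condition, the gradient estimates and the local-to-global property of $\RCD^*(K,N)$ metric measure spaces}, J. Geom. Anal. 26 (2016).

\bibitem{AMS19} L. Ambrosio, A. Mondino and G. Savar\'e, \emph{Nonlinear diffusion equations and curvature conditions in metric measure spaces}, Mem. Amer. Math. Soc. 262 (2019).

\bibitem{Ant} G. Antonelli, \emph{Universal volume growth bounds from positive intermediate curvature}, arXiv:2608.14507.

\bibitem{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

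\bibitem{Ban} V. Bangert, \emph{Analytische Eigenschaften konvexer Funktionen auf Riemannschen Mannigfaltigkeiten}, J. Reine Angew. Math. 307/308 (1979).

\bibitem{BHJ} S. Brendle, S. Hirsch and F. Johne, \emph{A generalization of Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{BBI} D. Burago, Y. Burago and S. Ivanov, \emph{A Course in Metric Geometry}, Amer. Math. Soc., 2001.

\bibitem{CaM} F. Cavalletti and E. Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).

\bibitem{Che} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem{CN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

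\bibitem{CuM} A. Cucinotta and A. Mondino, \emph{On manifolds with almost non-negative Ricci curvature and integrally-positive $k^{th}$-scalar curvature}, arXiv:2504.06865.

\bibitem{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem{Gig} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem{GMS} N. Gigli, A. Mondino and G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem{Gro} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

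\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{Han} B.-X. Han, \emph{Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds}, Adv. Math. 373 (2020).

\bibitem{Hon17} S. Honda, \emph{Spectral convergence under bounded Ricci curvature}, J. Funct. Anal. 273 (2017).

\bibitem{Hon20} S. Honda, \emph{New differential operator and noncollapsed RCD spaces}, Geom. Topol. 24 (2020).

\bibitem{HHL} X. Hu, Z. Huang and Y. Liu, \emph{Scalar curvature distribution, collapse and mixed tangent cones under lower Ricci bounds}, arXiv:2612.27162.

\bibitem{IRV} J. Itoh, J. Rouyer and C. V\^{\i}lcu, \emph{Moderate smoothness of most Alexandrov surfaces}, Internat. J. Math. 26 (2015).

\bibitem{Ket} C. Ketterer, \emph{Cones over metric measure spaces and the maximal diameter theorem}, J. Math. Pures Appl. 103 (2015).

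\bibitem{KZ} B. Kong and X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.

\bibitem{LP} N. Lebedeva and A. Petrunin, \emph{Curvature tensor of smoothable Alexandrov spaces}, Geom. Topol. 28 (2024).

\bibitem{LL} C. Li and R. Li, \emph{Sharp asymptotics and rigidity of Gromov's conjecture of volume growth}, arXiv:2612.22568.

\bibitem{LS} A. Lytchak and S. Stadler, \emph{Ricci curvature in dimension 2}, J. Eur. Math. Soc. 25 (2023).

\bibitem{MY} L. Mazurowski and X. Yao, \emph{Scalar curvature lower bounds under intrinsic flat convergence}, arXiv:2612.50725.

\bibitem{Ric} T. Richard, \emph{Canonical smoothing of compact Aleksandrov surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem{Sav} G. Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).

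\bibitem{Vil} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\bibitem{WXZZ} J. Wang, Z. Xie, B. Zhu and X. Zhu, \emph{Positive scalar curvature meets Ricci limit spaces}, Manuscripta Math. 175 (2024); arXiv:2212.10416.

\bibitem{Wang} M.-T. Wang, \emph{Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension}, Invent. Math. 148 (2002).

\bibitem{ZZ} B. Zhu and X. Zhu, \emph{Optimal diameter estimate of three-dimensional Ricci limit spaces}, arXiv:2302.09415.

\end{thebibliography}

\end{document}
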